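\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\bq}{\mathbb{Q}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\modm}{\mathcal{M}}
\newcommand{\ca}{\mathcal{A}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Counting multicurves by crossing number]{Counting multicurves by crossing number and the Euler characteristic of the moduli space of curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15; 57K20; 05A15}

\begin{abstract}
Norbury showed that the orbifold Euler characteristic of $\modm_g$ is the genus $g$ symplectic invariant of the curve $xy-y^2=1$. We prove that this is the constant term of an identity of $q$-series. When the curve is deformed by a partial theta function, the coefficient of $q^k$ in the symplectic invariant counts mapping class group orbits of filling multicurves with $k$ crossings. The other Eynard-Orantin invariants solve the same problem on surfaces with boundary. We deduce exact formulae for these counts in terms of quasimodular forms, and asymptotics proportional to the Weil-Petersson volume of $\modm_g$.
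\end{abstract}

\maketitle

\section{Introduction}

For $|q|<1$ let $C_q$ be the plane curve
\begin{equation}\label{eq:curve}
x=z+\frac1z,\qquad y=\sum_{j\geq0}(-1)^jq^{j(j+1)/2}z^{2j+1}=z-qz^3+q^3z^5-\cdots.
\end{equation}
The recursion of Eynard and Orantin \cite{EO} assigns to it multidifferentials $\omega^g_n(C_q)$ and symplectic invariants $F^{(g)}(C_q)$. The curve $C_0$ is $xy-y^2=1$, and the main theorem of Norbury \cite{Nor} is that $F^{(g)}(C_0)=\chi(\modm_g)$. Here we identify every other coefficient of the power series $F^{(g)}(C_q)$.

A {\em multicurve} on a closed oriented surface $S$ is a finite multiset of homotopy classes of unoriented closed curves, none of them contractible or a proper power. The curves need not be simple or disjoint. The {\em crossing number} $c(\gamma)$ is the least number of double points in a generic drawing of $\gamma$. We say that $\gamma$ {\em fills} if every drawing meets every non-contractible closed curve. Its stabiliser $\Aut\gamma$ in the mapping class group $\Mod(S)$ is then finite.

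\begin{theorem}\label{th:symp}
For $g>1$,
\[F^{(g)}(C_q)=\chi(\modm_g)+\sum_{\gamma}\frac{q^{c(\gamma)}}{|\Aut\gamma|},\]
where the sum is over mapping class group orbits of filling multicurves on the closed surface of genus $g$.
\end{theorem}

Each weight on the right is the orbifold Euler characteristic of a moduli space of Riemann surfaces equipped with a multicurve of a given type. A filling type gives Teichm\"uller space modulo $\Aut\gamma$, and Norbury's theorem is the contribution of the empty multicurve.

The proof passes through surfaces with boundary. Let $S$ have genus $g$ and $n$ boundary components, with $b_i>0$ marked points on the $i$th, and let $\Mod(S)$ fix the boundary pointwise. A multicurve now also contains arcs, taken up to homotopy with fixed ends, with exactly one end at each marked point. Closed components may be parallel to the boundary. Filling is defined as before. Put
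\[N^q_{g,n}(b_1,\dots,b_n)=\prod_{i=1}^n\frac{(1-q)^{b_i/2}}{b_i}\cdot\sum_\gamma q^{c(\gamma)},\]
summed over orbits of filling multicurves with no arc homotopic into the boundary. If $c(\gamma)=0$, such a multicurve is dual to a fatgraph with integer edge lengths. So $N^0_{g,n}$ is the lattice point count $N_{g,n}$ of \cite{Nor}, and the next theorem extends \cite[Theorem 2]{Nor}.

\begin{theorem}\label{th:main}
For $n>0$ and $2g-2+n>0$, the expansion of $\omega^g_n(C_q)$ at $z_i=0$ is
\[\omega^g_n(C_q)=\sum_{b_i>0}N^q_{g,n}(b_1,\dots,b_n)\prod_{i=1}^nb_iz_i^{b_i-1}dz_i.\]
\end{theorem}

Both theorems come from a differential equation in $q$, for which the two theorems of Norbury supply the initial conditions. Let $W_{g,n}(b_1,\dots,b_n)$ be the sum of $q^{c(\gamma)}/|\Aut\gamma|$ over orbits of all filling multicurves, boundary-parallel arcs being allowed.

\begin{theorem}[Deformation equation]\label{th:def}
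There are series $\lambda_m\in q\,\bq[[q]]$, tending to $0$ $q$-adically, such that for all $(g,n)\neq(0,0),(1,0)$
\[q\frac{d}{dq}W_{g,n}(b_1,\dots,b_n)=\sum_{m>0}\lambda_mW_{g,n+1}(b_1,\dots,b_n,m).\]
\end{theorem}

Norbury remarked that the Euler characteristic and the Weil-Petersson volume $V_g=\int_{\overline{\modm}_g}\exp(2\pi^2\kappa_1)$ both occur as symplectic invariants. By Theorem~\ref{th:symp} they are the two ends, $q=0$ and $q\to1$, of a single counting problem. Write $(q)_\infty=\prod_{j>0}(1-q^j)$.

\begin{cor}\label{th:asymp}
The series in Theorem~\ref{th:symp} is $(q)_\infty^{6-6g}$ times a quasimodular form of mixed weight at most $6g-6$. As $k\to\infty$,
\[\sum_{c(\gamma)\leq k}\frac{1}{|\Aut\gamma|}\sim\frac{V_g}{2^{5g-5}\pi^{6g-5}\sqrt{g-1}}\left(\frac{k}{g-1}\right)^{(6g-7)/4}e^{2\pi\sqrt{(g-1)k}},\]
where the sum is over orbits of filling multicurves on the closed surface of genus $g$.
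\end{cor}

\begin{cor}\label{th:single}
On the closed surface of genus $g>1$, the number of orbits of primitive filling closed curves with at most $k$ crossings is $\exp\big((2\pi+o(1))\sqrt{(g-1)k}\,\big)$.
\end{cor}

Norbury's theorem has been extended before in other directions. Formulae for $F^{(g)}$ in terms of Bernoulli numbers are known for curves of hypergeometric type, see \cite{IK}, and for many curves with a trivial $x$-$y$ dual \cite{Hock}. A refinement to Klein surfaces is given in \cite{CGGO}. Eynard \cite{Eyn} expresses $F^{(g)}$ of a general curve by intersection numbers.

The curve $C_q$ is not new. It is the spectral curve of the matrix model of \cite{JKMS} for the double-scaled SYK model, which is designed so that its disc amplitude counts chord diagrams by crossings. Okuyama \cite{Oku} studied the coefficients of $\omega^g_n(C_q)$ as discrete volumes and conjectured that they tend to Weil-Petersson volumes as $q\to1$. This was proved in \cite{DN,GMM}. Budd \cite{Budd} explained the disc amplitude by means of boundary metrics of planar maps. We know of no earlier identification of the stable invariants of $C_q$ with counts of curves on surfaces. For the counting problem itself, Aougab and Souto \cite{AS}, building on work of Sapir, bounded the number of orbits of closed curves above and below by two different exponentials in $\sqrt k$.

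Section~\ref{sec:back} sets up diagrams of multicurves and recalls the recursion. Section~\ref{sec:glue} proves a formula for cutting a surface along an arc or a closed curve. It is used in Section~\ref{sec:def} to prove Theorem~\ref{th:def}, and then Theorems~\ref{th:symp} and \ref{th:main}. The corollaries are proved in Section~\ref{sec:limit}, and Section~\ref{sec:example} works out the first cases.

\section{Background}\label{sec:back}

\subsection{Multicurves and diagrams.}
Surfaces are compact and oriented, are not spheres or tori, and carry finitely many marked points on the boundary. Disconnected surfaces are treated one component at a time. We use standard facts about mapping class groups from \cite{FM}.

A {\em diagram} $G$ on $S$ is a generic immersion of a compact unoriented 1-manifold with one end at each marked point. The lifts of its components to the universal cover $\tilde S$ are its {\em lines}. We call $G$ {\em taut} if every line is a properly embedded interval or copy of $\br$, and any two lines meet at most once. In a taut diagram two lines meet exactly when their ends are linked. Hence it represents a multicurve $\gamma$ and has exactly $c(\gamma)$ double points. Every multicurve has a taut diagram: take geodesics in a hyperbolic metric with strictly convex boundary, use parallel copies for repeated curves, and perturb.

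We shall need diagrams that are not taut, and we compare them by the metrics they induce, as is done for the disc in \cite{Budd}. For $p,p'\in\tilde S$ off the lines, let $d_G(p,p')$ be the least number of times that a generic path from $p$ to $p'$ crosses lines of $G$. Two diagrams are {\em equivalent} if $d_G-d_{G'}$ is bounded and vanishes on pairs of points of $\partial\tilde S$. A {\em class} is an equivalence class of diagrams. A diagram {\em fills} if it meets every non-contractible closed curve.

\begin{lemma}\label{th:class}
{\rm(i)} All taut diagrams of a multicurve $\gamma$ lie in one class $[\gamma]$.

{\rm(ii)} If two diagrams agree outside a subsurface with non-empty boundary and are equivalent inside it, then they are equivalent.

{\rm(iii)} Filling depends only on the class. The stabiliser of a filling class in $\Mod(S)$ is finite, and it is trivial if $\partial S\neq\emptyset$.
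\end{lemma}

\begin{proof}
(i) Let $G$ be taut and suppose that a path crosses a line $l$ twice. Replace the part between two consecutive such crossings by a path running beside $l$. A line that crosses the new part does so once, so it also crossed the old part. The path has become shorter. Hence $d_G(p,p')$ is the number of lines separating $p$ from $p'$. On $\partial\tilde S$ this depends only on $\gamma$. Elsewhere, a change of taut diagram affects only the boundedly many lines that pass near $p$ or $p'$.

(ii) Cut a path where it meets the boundary of the subsurface. Each piece inside can be replaced by a homotopic piece that is no longer for the other diagram. So the two distances agree between points of the lifted boundaries, and every point is within bounded distance of these.

(iii) The diagram $G$ fills exactly when $d_G$-bounded sets are relatively compact, which depends only on the class. If $S$ is closed, the stabiliser preserves the function $\alpha\mapsto\lim d_G(p,\alpha^np)/n$ on conjugacy classes in $\pi_1(S)$. Its sublevel sets are finite, so a finite index subgroup fixes each curve in a filling family, and is therefore finite. If $\partial S\neq\emptyset$, argue in the same way with arcs between given boundary points, and use that $\Mod(S)$ is torsion-free.
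\end{proof}

By (i) and (ii), moving a strand across a double point does not change the class. We call this a {\em triangle move}.

A {\em state} on $S$ is a $\Mod(S)$-invariant formal sum of filling classes, with coefficients in $\bq[[q]]$, which involves finitely many orbits modulo each power of $q$. Its {\em mass} $|\cdot|$ is the sum over orbits of the coefficient divided by the order of the stabiliser. A taut filling diagram cuts $S$ into discs, so there are finitely many orbits with a given number of crossings, and
\[\Omega_S=\sum_{\gamma\ {\rm filling}}q^{c(\gamma)}[\gamma]\]
is a state. Its mass is $W_{g,n}(b_1,\dots,b_n)$.

The infinite sums below arise as follows. Diagrams on a surface $Y$ are completed to diagrams on $S$ by gluing, and this induces a homomorphism $\Mod(Y)\to\Mod(S)$. Given a state on $Y$, we take one term from each orbit of the kernel, complete it, and discard the result if it does not fill $S$. By Lemma~\ref{th:class}(iii), modulo any power of $q$ each filling class arises from only finitely many terms. So such sums are well-defined and may be rearranged.

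\subsection{Eynard-Orantin invariants.}
We follow the sign conventions of \cite{Nor}. Let $\omega^0_2=B=dz_1dz_2/(z_1-z_2)^2$. For $2g-1+n>0$ and $I=\{1,\dots,n\}$,
\begin{multline*}
\omega^g_{n+1}(z_0,z_I)=\sum_{\alpha=\pm1}\Res_{z=\alpha}\frac{-\int_{1/z}^zB(z_0,\cdot)}{2(y(z)-y(1/z))dx(z)}\Big[\omega^{g-1}_{n+2}(z,1/z,z_I)\\
+\sum\omega^{g_1}_{|I_1|+1}(z,z_{I_1})\,\omega^{g_2}_{|I_2|+1}(1/z,z_{I_2})\Big],
\end{multline*}
where the inner sum is over $g_1+g_2=g$ and $I_1\sqcup I_2=I$ with no factor $\omega^0_1$. In each variable these forms have poles only at $\pm1$ and change sign under $z\mapsto1/z$. For $g>1$ one sets
\[\omega^g_0=F^{(g)}=\frac{1}{2g-2}\sum_{\alpha=\pm1}\Res_{z=\alpha}\Phi(z)\omega^g_1(z),\qquad d\Phi=ydx.\]
They are unchanged by $(x,y)\mapsto(x/a,ay)$.

We use the variational formula \cite[Theorem 5.1]{EO} in the following form. Let a dot denote the derivative with respect to a parameter, and suppose that $\dot y\,dx-\dot x\,dy=d\phi$ with $\phi$ a polynomial in $z$. Then for $2g-2+n>0$ and $n\geq0$, differentiating at fixed $x(z_i)$,
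\begin{equation}\label{eq:var}
\dot\omega^g_n(z_I)=\Res_{z=\infty}\phi(z)\,\omega^g_{n+1}(z_I,z)=-\Res_{z=0}\phi(1/z)\,\omega^g_{n+1}(z_I,z).
\end{equation}
This applies to $C_q$ order by order, since $y$ is a polynomial modulo each power of $q$. From now on a dot means $q\,d/dq$.

\section{Gluing}\label{sec:glue}

A {\em cut} $\beta$ is a non-contractible simple closed curve, or a properly embedded arc that misses the marked points. We write $i(\gamma,\beta)$ for the geometric intersection number, the ends of an arc being held fixed.

\subsection{Collars.}
Let $R=\beta\times[0,1]$ be the collar of a cut, a rectangle or an annulus. Let $\ca_{b,b'}$ be the $q$-adically completed span of all classes in $R$ with $b$ ends on the first copy of $\beta$ and $b'$ on the second. For an arc we allow $b,b'\geq0$. For a closed cut we require $b,b'\geq1$ and take classes modulo the Dehn twist. A state on $R$ gives an element of $\ca$ by keeping one term from each twist orbit. Stacking collars defines an associative product on $\ca$.

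A {\em through arc} joins the two copies of $\beta$. Up to twisting there are $\epsilon_m$ diagrams consisting of $m$ disjoint through arcs, where $\epsilon_m=1$ for an arc and $\epsilon_m=m$ for a closed cut. Their average $e_m$ is idempotent. We define two more elements by summing $q^{c(\gamma)}[\gamma]$ over multicurves in $R$ up to twisting.
\begin{itemize}
\item For $D_m\in\ca_{m,m}$, sum over those in which every arc is a through arc. Closed components are allowed.
\item For $U_{b,m}\in\ca_{b,m}$, sum over those which have $m$ mutually disjoint through arcs and no closed component, and divide by $\epsilon_m$.
\end{itemize}
Let $U^*_{m,b}$ be the mirror image of $U_{b,m}$. Separating off the boundary-parallel arcs at the two ends of the collar gives the matrix identity
\begin{equation}\label{eq:UDU}
\Omega_R=UDU^*.
\end{equation}
These matrices are unchanged by multiplication on either side by $e={\rm diag}(e_m)$, which we use as the unit. The matrix $U$ is triangular with diagonal $e$, and $D_m\equiv\epsilon_me_m$ modulo $q$. So if all indices are restricted to be at most $L$, then (\ref{eq:UDU}) still holds and $\Omega_R$ has an inverse
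\[\Pi=\Pi_L=(U^*)^{-1}D^{-1}U^{-1}.\]

\subsection{Tracks.}
Identify a permutation $w$ with its taut diagram, which has $\ell(w)$ crossings, and put
\[P_k=\sum_{w\in S_k}q^{\ell(w)}w.\]
This is $D_k$ for a rectangle, the diagram version of the $q$-symmetriser of \cite{BS}. It is invertible and unchanged by a half-turn. So $P_k^{\pm1}$ can be inserted as a box in any band of $k$ parallel strands, and triangle moves let it slide along the band past other strands.

Divide the $m$ points at one end of a collar into consecutive blocks of sizes $a_i$, and those at the other end into blocks of sizes $b_j$. Let $w$ run over $S_m$ for a rectangle, and over all bijections of $\bz$ with $w(i+m)=w(i)+m$ for an annulus. In the latter case blocks and strands are understood in the universal cover. Then
\begin{equation}\label{eq:coset}
\sum_wq^{\ell(w)}w=\sum_dq^{\ell(d)}\,P_{\bf a}\,P_{\bf n}^{-1}\,d\,P_{\bf b}.
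\end{equation}
Here $d$ runs over the permutations in which strands that share a block at either end do not cross. Such a $d$ consists of bands of $n_{ij}$ parallel strands from block $i$ to block $j$, and is determined by the numbers $n_{ij}$. The factors $P_{\bf a},P_{\bf b},P_{\bf n}$ put a box $P$ on each block or band. To see (\ref{eq:coset}), use the standard factorisation of parabolic double cosets. Each $w$ is uniquely $udv$, with lengths adding, where $v\in\prod S_{b_j}$ and $u$ is a minimal coset representative for $\prod S_{a_i}/\prod S_{n_{ij}}$. The sum of $q^{\ell(u)}u$ is $P_{\bf a}P_{\bf n}^{-1}$.

A {\em track} $\tau$ on $S$ consists of finitely many switches and branches. The {\em switches} are disjoint small rectangles or collars of closed cuts, each with two opposite sides. The {\em branches} are paths in the complement of the switches which end on sides of switches or at marked points, and which may cross transversally. Each branch has a positive integer weight. The two sides of a switch have the same total weight, and each marked point is the end of one branch, of weight 1.

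A {\em route} is a maximal chain of lifted branches and switches in $\tilde S$ that crosses each of its switches from one side to the other. The track is {\em taut} if no route meets itself or closes up, and the intersection of any two routes is connected or empty. A multicurve {\em carried} by $\tau$ is a $\pi_1(S)$-invariant multiset of routes that runs along each branch as many times as its weight.

Define $\langle\tau\rangle$ as follows. Replace each branch of weight $k$ by a band of $k$ strands containing a box $P_k^{-1}$. Fill each switch with the left side of (\ref{eq:coset}). Multiply by $q$ for each double point at which bands cross.

\begin{lemma}\label{th:track}
If $\tau$ is taut then $\langle\tau\rangle=\sum q^{c(\gamma)}[\gamma]$, summed over the multicurves carried by $\tau$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:coset}) at every switch, taking the ends of the branches as blocks. Each old branch now carries $P_kP_k^{-1}P_k=P_k$, so it becomes a rectangular switch. The bands $n_{ij}$ carry $P^{-1}$. Prolonged side by side along the old branches, they become new branches. Thus $\langle\tau\rangle=\sum\langle\tau'\rangle$, with one track $\tau'$ for each choice of $d$ at every switch.

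A multicurve carried by $\tau$ determines how many of its routes pass from branch $i$ to branch $j$ at each switch. It is therefore carried by exactly one $\tau'$. Conversely the routes of $\tau'$ map injectively to routes of $\tau$.

Each $\tau'$ is taut. Consider the images in $\tau$ of two routes of $\tau'$. If these are disjoint, or cross once away from the switches, the same holds in $\tau'$. If they share just one switch, the routes cross at most once, inside $d$. If they share a chain of branches, the routes share the corresponding chain of new switches. They do not cross where they part, because bands of $d$ with a common block do not cross.

Now suppose that all switches are rectangles, as they are after one step. The sum of $\binom m2$ over the weights $m$ of the switches is at least the corresponding sum over branches, which is the sum over switches of $\tau'$. The inequality is strict unless every switch has only one branch on each side. By induction we may assume that this is so. Then the track is a union of arcs of weight 1 and of circles, and around each circle the boxes $P$ and $P^{-1}$ cancel. What remains is a taut diagram of the only carried multicurve $\gamma$, with coefficient $q^{c(\gamma)}$.
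\end{proof}

Nothing is discarded in Lemma~\ref{th:track}, and the multicurves need not fill. If there are annular switches, the identity is a sum over the choices of $d$ at those switches, of identities that are finite modulo each power of $q$. The lemma is related in spirit to the correspondence between words and multisets of primitive necklaces in \cite{GR}.

\subsection{The gluing formula.}
Let $S'$ be obtained from $S$ by cutting along finitely many disjoint cuts, the closed ones being non-peripheral and pairwise non-isotopic. Each cut gives two {\em sides} of $S'$. We write formulae for one cut. For several cuts, each factor from $\ca$ and each bound on $i(\gamma,\beta)$ occurs once for every cut.

Varying the numbers of marked points on the two sides makes $\Omega_{S'}$ a matrix of states, on which $\ca$ acts from the left and right by stacking. For such a matrix $A$, let $\tr A$ be obtained by gluing the sides in the diagonal entries and adding the results, according to the convention of Section~\ref{sec:back}. The kernel of $\Mod(S')\to\Mod(S)$ is generated by the differences of the twists about the two sides of each closed cut. Clearly $\tr(aA)=\tr(Aa)$ for a matrix $a$ over $\ca$.

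Call a multicurve on $S'$ {\em reduced} if no arc is homotopic into a side. Its {\em skeleton} $\xi$ is obtained by deleting closed components parallel to a side and letting the ends on the sides slide freely. A multicurve on $S$ also has a skeleton: put it in minimal position with the cuts, and cut.

Draw a skeleton by shrinking each side to an ideal point and taking geodesics. Equal arcs form bands. Two lifted bands cross at most once, and not at all if they end on the same lift of a side. Insert $P_k^{-1}$ in each band of $k$ arcs, and multiply by $q$ for each double point outside the boxes. The boxes can be slid to the sides, so by Lemma~\ref{th:class} the result depends only on $\xi$, up to rotating the ends around closed sides. Sum over all filling skeleta and over all such rotations, and divide by $\epsilon_m$ for each side with $m$ ends. This defines a matrix of states $\Xi$.

\begin{prop}\label{th:glue}
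We have $\Omega_{S'}=UD\,\Xi\,DU^*$. Before non-filling terms are discarded, the contribution of a skeleton $\xi$ to $\tr(D\,\Xi)$ is $\sum q^{c(\gamma)}[\gamma]$, summed over the multicurves on $S$ with skeleton $\xi$. Consequently, with indices restricted to be at most $L$,
\begin{equation}\label{eq:glue}
\tr(\Pi\,\Omega_{S'})=\tr(D\,\Xi)=\sum_{\substack{\gamma\ {\rm filling}\\ i(\gamma,\beta)\leq L}}q^{c(\gamma)}[\gamma].
\end{equation}
\end{prop}

\begin{proof}
We begin with the second statement. For a closed cut, $D_m$ is the sum of $q^{\ell(w)}w$ modulo twists, stacked with any number of circles parallel to the cut. The sum over rotations in $\Xi$ restores the twists. Fix the number of these circles. Form a track whose switches are the collars and whose branches are the bands of $\xi$. Add the closed curves of $\xi$ and the circles, weighted by multiplicity, each with one small switch. The contribution in question is $\langle\tau\rangle$.

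The lifts of the cuts divide $\tilde S$ into pieces arranged in a tree. No arc of $\xi$ is homotopic into a side, so a route never backtracks in this tree. Suppose that two routes share a switch. Then they share an interval of switches, together with the branches between them, since a branch is determined by the two lifted sides that it joins. They do not meet again, because branches leaving a common side are disjoint and lead to different pieces. Two routes with no common switch visit at most one common piece, and cross at most once there. So $\tau$ is taut.

Each line of a multicurve with skeleton $\xi$ follows a unique route, through the lifted cuts that separate its ends, and the route determines the ends. So the carried multicurves are exactly those with skeleton $\xi$ and the given number of components parallel to the cuts. Lemma~\ref{th:track} gives the second statement.

Apply the same argument to $S'$ with a separate collar attached to each side, using branches of weight 1 to reach the marked points. It shows that $D\,\Xi\,D$ is the sum of $q^{c(\gamma)}[\gamma]$ over reduced filling multicurves on $S'$. The factors $U$ and $U^*$ restore the arcs homotopic into the sides, which proves the first statement. Now (\ref{eq:glue}) follows from cyclicity of the trace, since a filling multicurve has a filling skeleton.
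\end{proof}

\section{The deformation equation}\label{sec:def}

\subsection{Inserting a disc.}
Let $S$ be connected, and let $S^\circ$ be $S$ with an open disc, the {\em hole}, removed from its interior. Let $K$ be the kernel of the surjection $\Mod(S^\circ)\to\Mod(S)$. A {\em cap} is a sequence $\Lambda=(\Lambda_m)_{m>0}$ tending to $0$ $q$-adically, where $\Lambda_m$ is a $q$-adically convergent combination of diagrams in the disc that have $m$ ends and are connected as subsets of the disc. Define
\[\nabla\Omega_S=\sum_{m>0}\ \sum_{\gamma\ {\rm mod}\ K}q^{c(\gamma)}\,[\gamma]\cup\Lambda_m,\]
where $\gamma$ runs over filling multicurves on $S^\circ$ with $m$ ends on the hole.

Each complementary region of a connected diagram in the disc meets the boundary in at most one interval. Hence every term of $\nabla\Omega_S$ fills $S$, and nothing is discarded. Each $\Mod(S^\circ)$-orbit of multicurves $\gamma$ is free, and modulo $K$ it becomes a free $\Mod(S)$-orbit. Therefore
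\begin{equation}\label{eq:mass}
|\nabla\Omega_S|=\sum_{m>0}|\Lambda_m|\,W_{g,n+1}(b_1,\dots,b_n,m).
\end{equation}
We shall choose $\Lambda$ so that $\nabla\Omega_S=\dot\Omega_S$ for the disc, and then show that the two sides behave in the same way under gluing.

\begin{lemma}\label{th:disc}
There is a cap $\Lambda$, divisible by $q$, such that $\nabla\Omega_\Delta=\dot\Omega_\Delta$ for the disc $\Delta$ with any number of marked points.
\end{lemma}

\begin{proof}
With no marked points both sides vanish. Otherwise $\nabla\Omega_\Delta=UDU^*\Lambda$, where the matrices are those of a closed cut.

Let $U^c$ be the part of $U$ in which every arc is joined to a through arc by a chain of crossings. Let $V$ be the part of $U$ in which no through arc is crossed, so that an arbitrary chord diagram lies in each gap between through arcs. Let $\kappa_m$ be the sum of $c(\gamma)q^{c(\gamma)}[\gamma]$ over connected chord diagrams with $m$ ends. Then
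\[U=VU^c,\qquad\dot\Omega_\Delta=V\kappa.\]
For the first identity, separate off the arcs that are not joined to a through arc. For the second, $\dot\Omega_\Delta$ counts chord diagrams with a chosen crossing, and we separate off the chords not joined to that crossing. Now put
\[\Lambda=(U^*)^{-1}D^{-1}(U^c)^{-1}\kappa.\]
Connectedness gives $\kappa_m=O(q^{m/2-1})$ and $U^c_{b,m}=O(q^{(b-m)/2})$, and the latter bound passes to the inverse. The entries $(U^*)^{-1}_{m,b}$ vanish unless $b\geq m$. So the sum defining $\Lambda_m$ converges and is $O(q^{m/2-1})$. It is divisible by $q$ because $\kappa$ is. Stacking a diagram of $U^c$, $D$ or $U^*$ around a connected diagram leaves it connected, and the inverses are series in such diagrams. Thus $\Lambda$ is a cap, and $UDU^*\Lambda=V\kappa$.
\end{proof}

\begin{lemma}\label{th:leib}
Let $\beta$ be a non-separating arc in $S$ or, if $S$ is closed, a non-separating simple closed curve. For any cap,
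\[\nabla\Omega_S=\lim_{L\to\infty}\tr\big(\Pi\,\nabla\Omega_{S'}-\Pi\,(\nabla\Omega_R)\,\Pi\,\Omega_{S'}\big),\]
where the coefficient of each class is eventually constant modulo each power of $q$.
\end{lemma}

\begin{proof}
Let $T$ be the following graph. Its vertices are the isotopy classes of cuts in $S^\circ$ that become isotopic to $\beta$ in $S$. Its edges are the pairs that bound a collar containing the hole.

{\em The graph $T$ is a tree.} For closed curves this is due to Kent, Leininger and Schleimer \cite{KLS}, and the argument works for arcs too. By the Birman exact sequence, $K$ modulo the twist about the hole is $\pi_1(S)$, acting by pushing the hole. It is transitive on vertices and on edges. Fix a lift of the hole to $\tilde S$. The lifts of any cut isotopic to $\beta$ correspond canonically to the lifts of $\beta$. So the piece containing the chosen lift of the hole is a vertex of the tree dual to the lifts of $\beta$. This defines an equivariant map from $T$ to the dual tree. The stabilisers of a vertex and an edge of the dual tree are $\pi_1(S')$ and $\pi_1(R)$. Pushes along loops in $S'$ and $R$ also fix the corresponding vertex and edge of $T$, so the map is an isomorphism. The stabilisers $K_v$ and $K_e$ in $K$ are thus the images of the groups defined like $K$ for $S'$ and for $R$.

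{\em Sublevel sets are subtrees.} Let $\gamma$ fill $S^\circ$, and let $T_L(\gamma)$ be the full subgraph on the cuts $\beta'$ with $i(\gamma,\beta')\leq L$. It is finite since $\gamma$ fills. Take two distinct vertices $\beta_1,\beta_2$ of it, in minimal position in $S^\circ$ with each other and with $\gamma$. If their interiors are disjoint, they are adjacent. Otherwise, being isotopic in $S$, they form an innermost bigon in $S$, which for arcs may have a corner at a common end. By minimality the bigon contains the hole. We may suppose that its side on $\beta_2$ meets $\gamma$ no more often than its side on $\beta_1$. Pushing $\beta_1$ across the bigon gives an adjacent vertex of $T_L(\gamma)$ that meets $\beta_2$ fewer times. By induction $T_L(\gamma)$ is connected. So for large $L$
\begin{equation}\label{eq:tree}
1=\#\{\text{vertices of }T_L(\gamma)\}-\#\{\text{edges of }T_L(\gamma)\}.
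\end{equation}

{\em Summation.} Modulo a power of $q$, finitely many $K$-orbits of multicurves contribute to a given coefficient of $\nabla\Omega_S$. Take $L$ so large that (\ref{eq:tree}) holds for all of them, and insert it in the definition. Since $K$ acts freely on filling multicurves, we obtain the same coefficient of
\[\sum_{\substack{\gamma\ {\rm mod}\ K_v\\ i(\gamma,\beta)\leq L}}q^{c(\gamma)}[\gamma]\cup\Lambda\ -\sum_{\substack{\gamma\ {\rm mod}\ K_e\\ i(\gamma,\beta_\pm)\leq L}}q^{c(\gamma)}[\gamma]\cup\Lambda,\]
where $\beta_\pm$ are parallel copies of $\beta$ on either side of the hole.

We claim that the first sum is $\tr(\Pi\,\nabla\Omega_{S'})$. Cutting $S^\circ$ along $\beta$ gives $(S')^\circ$. Let $\Xi$ be the matrix of Proposition~\ref{th:glue} for this cutting, and let $\Xi\cup\Lambda$ be the result of capping it. The first statement of the proposition gives $\nabla\Omega_{S'}=UD(\Xi\cup\Lambda)DU^*$, so
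\[\tr(\Pi\,\nabla\Omega_{S'})=\tr\big(D(\Xi\cup\Lambda)\big).\]
The right side is a sum over orbits of the kernel of $\Mod((S')^\circ)\to\Mod(S)$. We may instead form it by first gluing the sides, and then capping and summing modulo $K_v$. By the second statement of the proposition this gives the terms $q^{c(\gamma)}[\gamma]\cup\Lambda$, where $\gamma$ has a filling skeleton and $i(\gamma,\beta)\leq L$. Such a $\gamma$ meets every curve parallel to the hole. If it does not fill $S^\circ$, it therefore misses a curve that is non-contractible in $S$, and its terms are discarded. This proves the claim.

Cutting $S^\circ$ along both $\beta_+$ and $\beta_-$ gives $S'\sqcup R^\circ$. The same argument with these two cuts shows that the second sum is $\tr(\Pi\,(\nabla\Omega_R)\,\Pi\,\Omega_{S'})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:def}]
Take the cap of Lemma~\ref{th:disc} and put $E_S=\dot\Omega_S-\nabla\Omega_S$. Differentiate (\ref{eq:glue}), using $\dot\Pi=-\Pi\,\dot\Omega_R\,\Pi$, and subtract the identity of Lemma~\ref{th:leib}. This gives
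\[E_S=\lim_{L\to\infty}\tr\big(\Pi\,E_{S'}-\Pi\,E_R\,\Pi\,\Omega_{S'}\big).\]
We know that $E_S=0$ for discs. Any other surface with boundary has a non-separating arc. Its collar is a disc, and cutting along it lowers the rank of the fundamental group. By induction $E_S=0$ for all surfaces with boundary. If $S$ is closed, then both $S'$ and the annulus $R$ have boundary, so again $E_S=0$. Taking masses and using (\ref{eq:mass}) proves the theorem, with $\lambda_m=|\Lambda_m|$.
\end{proof}

\subsection{Comparison with the recursion.}
It remains to find the $\lambda_m$, which we do from the disc and the annulus. For an element of $\ca$, let $|\cdot|$ be the sum of its coefficients.

\begin{lemma}\label{th:annulus}
For a closed cut, $|D_m|=m(1-q)^{-m}$, and $|U_{b,m}|=\binom bj(1-q)^{-j}$ where $b=m+2j$.
\end{lemma}

\begin{proof}
Bott's formula \cite[Chapter 7]{BB} says that the length generating function of the affine symmetric group is $(1-q^m)/(1-q)^m$. The rotations give a factor $m$, and the circles parallel to the cut give $1/(1-q^m)$. This is the first formula.

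For the second we use a juggling argument, as in \cite{ER}. In the universal cover, $|U_{b,m}|$ counts $b$-periodic partial matchings of $\bz$ with $j$ arcs in each period. The unmatched points are the through arcs. For an arc with ends $s<t$, let $r(s)$ be the number of points between $s$ and $t$ that are unmatched or are matched to a point left of $s$. The crossing number is the sum of $r(s)$ over a period.

Sweep from right to left, keeping a list of the points passed and not yet matched, nearest first. A point that is not a left end is put at the front of the list. A left end $s$ is matched with the entry that has $r(s)$ entries before it, and that entry is removed. If an entry is traced backwards in time, its place in the list drops by at least $(b-j)-j=m>0$ in each period. So the partner of $s$ is determined by finitely many steps of the sweep, whatever the list was before them. Hence every periodic choice of left ends and of numbers $r(s)\geq0$ comes from exactly one matching. There are $\binom bj$ choices of left ends, and each contributes $(1-q)^{-j}$.
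\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:symp} and \ref{th:main}]
Put $X=x/\sqrt{1-q}$ and $Y=y\sqrt{1-q}$. This does not change the invariants. For a multidifferential $\eta$ write
\[\eta[b_1,\dots,b_n]=\Res_{z_1=0}\cdots\Res_{z_n=0}\ \prod_iX(z_i)^{b_i}\,\eta.\]
Since $\Res_{z=0}x^{m+2j}z^{m-1}dz=\binom{m+2j}{j}$, these numbers, for $b_i>0$, determine any $\eta$ that is regular at the origin.

Let $\nu^g_n$ be the series on the right of Theorem~\ref{th:main}. Boundary-parallel arcs are restored by applying $U$ at each boundary component, so Lemma~\ref{th:annulus} gives
\begin{equation}\label{eq:W}
W_{g,n}(b_1,\dots,b_n)=\nu^g_n[b_1,\dots,b_n],\qquad W_{0,2}(b_1,b_2)=\frac{dz_1dz_2}{(1-z_1z_2)^2}[b_1,b_2].
\end{equation}
For the disc, the Touchard--Riordan formula \cite{Rio} states that
\[W_{0,1}(2k)=(1-q)^{-k}\sum_{j\geq0}(-1)^jq^{j(j+1)/2}\left[\binom{2k}{k-j}-\binom{2k}{k-j-1}\right].\]
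By (\ref{eq:curve}) this says that $W_{0,1}(b)=(-YdX)[b]$.

Now
\[\dot YdX-\dot XdY=\dot y\,dx-\frac{q}{2(1-q)}\,d(xy)=d\phi,\]
where $\phi$ is divisible by $q$ and is a polynomial in $z$ modulo each power of $q$. Define $\lambda'_m$ by $-\phi(z)-\phi(1/z)=\sum_{m\geq0}\lambda'_mX^m$. Then by (\ref{eq:W})
\[\dot W_{0,1}(b)=(-d\phi)[b]=\sum_{m>0}\lambda'_mW_{0,2}(b,m).\]
By Theorem~\ref{th:def} the $\lambda_m$ satisfy the same equations. By (\ref{eq:W}) these equations determine the polar part of $\sum\lambda_mX^m$ at $z=0$. Hence $\lambda_m=\lambda'_m$ for $m>0$.

Since $\omega^g_{n+1}$ is regular at $z=0$, the variational formula (\ref{eq:var}) now reads
\[q\frac{d}{dq}\,\omega^g_n[b_1,\dots,b_n]=\sum_{m>0}\lambda_m\,\omega^g_{n+1}[b_1,\dots,b_n,m].\]
This is the system of Theorem~\ref{th:def}. As $q$ divides every $\lambda_m$, it determines the coefficients of $q^k$, for $k>0$, from those of lower powers. For $n>0$ the two solutions agree at $q=0$ by \cite[Theorem 2]{Nor}. So $\omega^g_n=\nu^g_n$, which is Theorem~\ref{th:main}. The case $n=0$ then shows that $F^{(g)}(C_q)-W_{g,0}$ is independent of $q$. A filling multicurve on a closed surface has a crossing, so the constant is $F^{(g)}(C_0)$. This equals $\chi(\modm_g)$ by \cite[Theorem 1]{Nor}.
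\end{proof}

\section{The limit $q\to1$.}\label{sec:limit}

\begin{proof}[Proof of Corollary~\ref{th:asymp}]
Let $G_{2j}=-B_{2j}/4j+\sum_{n>0}\sigma_{2j-1}(n)q^n$ be the Eisenstein series, and put $z=\pm e^u$. The recursion sees only the part of $y$ that is odd in $u$. By the Jacobi triple product, near either branch point we may therefore replace $ydx$ by
\[2(q)_\infty^3\,u\exp\Big(-2\sum_{j>0}G_{2j}\frac{(2u)^{2j}}{(2j)!}\Big)\sinh u\,du.\]
The invariant $F^{(g)}$ is homogeneous of degree $2-2g$ in $ydx$. It is a polynomial in finitely many Taylor coefficients of $ydx$ and of the regular part of $B$, and in the inverses of the leading coefficients of $ydx$. Hence $(q)_\infty^{6g-6}F^{(g)}$ is a polynomial in the $G_{2j}$.

Substitute $u=t\zeta$ and let $t\to0$ with the $t^{2j}G_{2j}$ held fixed. The form above, divided by $2t^3(q)_\infty^3$, has a limit. The kernel $B$ tends to $d\zeta d\zeta'/(\zeta-\zeta')^2$ at each branch point, and to $0$ between the two. So $t^{6g-6}$ times our polynomial has a limit, and its weight is at most $6g-6$.

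Now take $q=e^{-t}$, with $t\to0$ in a sector $|\arg t|\leq\theta<\pi/2$. This is the limit studied in \cite{Oku,DN,GMM}. By modularity $t^{2j}G_{2j}\to(2j-1)!\sum_{n>0}n^{-2j}$, so the limiting form is $\frac{1}{2\pi}\sin(2\pi\zeta)\,\zeta d\zeta$. The curve $x=\zeta^2/2$, $y=\sin(2\pi\zeta)/2\pi$ has $F^{(g)}=V_g$ \cite{EOWP}. There are two branch points, and $(q)_\infty\sim\sqrt{2\pi/t}\,e^{-\pi^2/6t}$. So
\[F^{(g)}(C_q)\sim2\big(2t^3(q)_\infty^3\big)^{2-2g}V_g\sim2^{3-2g}(2\pi t)^{3-3g}\,V_g\,e^{\pi^2(g-1)/t}.\]

Ingham's Tauberian theorem \cite{Ing} states that if $a_k\geq0$ is non-decreasing and $\sum a_ke^{-kt}\sim Ct^se^{A/t}$ in every such sector, then
\[a_k\sim\frac{C}{2\sqrt\pi}\,A^{s/2+1/4}\,k^{-s/2-3/4}\,e^{2\sqrt{Ak}}.\]
By Theorem~\ref{th:symp} it applies to $(F^{(g)}(C_q)-\chi(\modm_g))/(1-q)$, with $s=2-3g$, $A=\pi^2(g-1)$ and $C=2^{3-2g}(2\pi)^{3-3g}V_g$. This gives the stated formula.
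\end{proof}

\begin{proof}[Proof of Corollary~\ref{th:single}]
Finite subgroups of $\Mod(S)$ have bounded order, so the upper bound follows from Corollary~\ref{th:asymp}. For the lower bound we follow the approach of \cite{AS}. Fix a hyperbolic metric. It has $e^{(1+o(1))\ell}$ primitive closed geodesics of length at most $\ell$. All but a vanishing proportion of them become equidistributed, and have $(1+o(1))\ell^2/(4\pi^2(g-1))$ crossings \cite{Lal}. After division by $\ell$, these geodesics lie in a fixed compact set of filling currents, a neighbourhood of a multiple of the Liouville current \cite{Bon}. The mapping class group acts properly discontinuously on filling currents, so each orbit contains a bounded number of them. Taking $\ell=(2\pi-\delta)\sqrt{(g-1)k}$ for small $\delta>0$ gives the lower bound.
\end{proof}

\noindent{\em Remark.} Corollary~\ref{th:single} gives only the exponent. Our generating functions do not record the number of components, and we do not obtain an asymptotic formula for connected curves.

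\section{Examples}\label{sec:example}

The first invariants are conveniently written using MacMahon's series
\[A_j=\sum_{0<n_1<\dots<n_j}\ \prod_{i=1}^j\frac{q^{n_i}}{(1-q^{n_i})^2}.\]
When the sum of the $b_i$ is even, the recursion gives, as in \cite{Oku},
\[N^q_{0,3}(b_1,b_2,b_3)=\frac{1}{(q)_\infty^3},\qquad N^q_{1,1}(b)=\frac{1}{(q)_\infty^3}\left(\frac{b^2-4}{48}+\frac{A_1}{2}\right).\]
For instance, the orbits of filling multicurves on the one-holed torus with exactly one arc have generating function $2N^q_{1,1}(2)/(1-q)=q+7q^2+\cdots$.

In genus two, the one-cut formula of \cite{ACKM} gives
\[(q)_\infty^6F^{(2)}(C_q)=-\frac{1}{240}+\frac{A_1}{40}-\frac{9A_1^2}{80}+\frac{A_2}{12}+\frac{21A_1^3}{5}-\frac{29A_1A_2}{4}+\frac{35A_3}{12},\]
so that
\[F^{(2)}(C_q)=-\frac{1}{240}+\frac{15}{4}q^3+\frac{823}{16}q^4+\frac{1959}{5}q^5+\cdots.\]
The first coefficients can be compared with weighted counts of four-valent maps of genus two. Such a map has at least three vertices, and those with three have total weight $15/4$. Those with four vertices have total weight $2007/16$. Of this, maps with a monogon account for $45$ and maps with a bigon for $45/2$, while the pairs of maps related by a triangle move have weight $13/2$. Subtracting these three numbers leaves $823/16$. At the other end, $A_j\sim(\pi/t)^{2j}/(2j+1)!$ for $q=e^{-t}$. The last three terms of the formula are then asymptotic to $43\pi^6/(4320\,t^6)$, in agreement with $V_2=43\pi^6/2160$.

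Lemma~\ref{th:track} can also be used directly on a surface with no marked points. Cut a pair of pants into two hexagons along three arcs. A skeleton has $a$, $b$ and $c$ parallel arcs around the three boundary components in each hexagon. Summing coefficients in the lemma shows that the multicurves with this skeleton have generating function
\[\frac{[a+b]!\,[b+c]!\,[c+a]!}{([a]!\,[b]!\,[c]!)^2},\qquad[k]!=\prod_{j=1}^k\frac{1-q^j}{1-q}.\]
Adding a boundary curve raises one of $a,b,c$ by 1 and creates no crossing. Letting $a,b,c\to\infty$ therefore counts every multicurve without boundary-parallel components exactly once, and the limit is $(q)_\infty^{-3}=1+3q+9q^2+22q^3+\cdots$. So the multisets of primitive closed geodesics with $k$ crossings on the thrice-punctured sphere are equinumerous with the three-coloured partitions of $k$. The three with one crossing are the figure eights.

\end{document}
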